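\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\re}{Re}

\title{The Erd\H{o}s discrepancy of short segments is logarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

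\begin{document}
\maketitle

\begin{abstract}
Colour the positive integers by $\pm1$, and call $\{(a+1)d,\dots,(a+h)d\}$ a \emph{segment} with $h$ terms. By Tao's solution of the Erd\H{o}s discrepancy problem, the sums of the colouring over segments are unbounded. We determine how fast they must grow with the number of terms. For every $H$, every colouring has a segment with at most $H$ terms whose sum has absolute value at least $c\log H$, where $c>0$ is an absolute constant. The colouring of Borwein, Choi and Coons shows that this order is optimal.

The bound holds for all complex sequences of modulus one. It fails for unit vectors in a Hilbert space, where $O(\sqrt{\log H})$ is attainable. The proof transfers the problem to arithmetic progressions in a cyclic group. There it biases the starting point of a progression by a Riesz product whose frequencies depend on the common difference.
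\end{abstract}

\section{Introduction}

Let $f:\N\to\C$ and $H\in\N$. The \emph{segment discrepancy} of $f$ at length $H$ is
\[
\Delta_f(H):=\sup\Big\{\Big|\sum_{j=a+1}^{a+h}f(jd)\Big|\ :\ d\ge1,\ a\ge0,\ 1\le h\le H\Big\}.
\]
Erd\H{o}s \cite{Erdos} asked whether the sums $\sum_{j\le m}f(jd)$ are unbounded for every $f:\N\to\{\pm1\}$. Equivalently, he asked whether $\Delta_f(H)\to\infty$. Tao \cite{Tao} proved that this is so, and the rate of growth remained open.

The standard example of slow growth is due to Borwein, Choi and Coons \cite{BCC}. Let $\chi$ be the non-principal character modulo $3$, and set $f(3^km)=\chi(m)$ for $3\nmid m$. This function is completely multiplicative. Among at most $H$ consecutive integers, those of a given $3$-adic valuation contribute $0$ or $\pm1$ to the sum, and at most one integer is divisible by a power of $3$ exceeding $H$. Hence
\begin{equation}\label{eq:upper}
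\Delta_f(H)\le\log_3H+2 .
\end{equation}
Tao's theorem also holds for unit vectors in a Hilbert space. There one may take $f(3^km)=\chi(m)v_k$ with orthonormal $v_k$, as in \cite{Tao}, and the bound drops to $\sqrt{\log_3H+2}$. Thus no argument that applies to Hilbert spaces can reach the order in \eqref{eq:upper}.

Our main result is that this order is the correct one for scalars.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that every $f:\N\to\C$ with $|f|\equiv1$ satisfies
\[
\Delta_f(H)\ge c\log H\qquad\text{for all }H\ge1.
\]
In particular, the minimum of $\Delta_f(H)$ over all $f:\N\to\{\pm1\}$ is $\Theta(\log H)$.
\end{thm}

We derive it from an inequality for periodic functions. Call $G:\Z/Q\Z\to[-1,1]$ \emph{$(H,K)$-balanced} if
\[
\Big|\sum_{j=1}^hG(t+uj)\Big|\le K\qquad\text{for all }t\in\Z/Q\Z,\quad u\in(\Z/Q\Z)^\times,\quad h\le H .
\]
Write $G_b(t)=G(bt)$ and $\wh G(\theta)=\frac1Q\sum_tG(t)e(-\theta t)$, where $e(y)=e^{2\pi iy}$. For $q\mid Q$, the \emph{energy} of $G$ at denominator $q$ is
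\[
V_q(G):=\sum_{x\in(\Z/q\Z)^\times}|\wh G(x/q)|^2 .
\]

\begin{thm}\label{thm:periodic}
There are absolute constants $C,H_0$ with the following property. If $H\ge H_0$, $Q=\lcm(1,\dots,H)$ and $G:\Z/Q\Z\to[-1,1]$ is $(H,K)$-balanced, then
\[
\sum_{p,i,k}V_{p^i}(G_{p^{k-i}})\log p\le C(K+1).
\]
The sum is over primes $p$ and integers $i,k\ge1$ with $p^i\le H^{1/100}$ and $H^{4/5}\le p^k\le H^{9/10}$.
\end{thm}

Theorem~\ref{thm:main} measures a segment by its number of terms, and gives no bound on its location. Erd\H{o}s also suggested that $\max_{md\le N}|\sum_{j\le m}f(jd)|$ is at least of order $\log N$. That statement measures a progression by its largest element, and we do not settle it. We also leave the value of the constant open.

\begin{question}
Is the minimum of $\Delta_f(H)$ over all $f:\N\to\{\pm1\}$ equal to $(1+o(1))\log_3H$?
\end{question}

\section{Related Work}

Here we describe the earlier results closest to ours, identify the ideas that we borrow, and record two consequences of Theorem~\ref{thm:main}.

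\subsection{The Erd\H{o}s discrepancy problem}

Tao's proof \cite{Tao} starts from a reduction of the Polymath5 project, which averages over dilations in order to pass to random completely multiplicative functions. It then applies the logarithmically averaged Elliott theorem \cite{TaoElliott}, which rests on work of Matom\"aki and Radziwi\l\l{} \cite{MR}. The last step is a mean square estimate for functions resembling a character. McNamara \cite{McNamara} obtained a quantitative version, with a small power of $\log\log N$ for progressions inside $[1,N]$.

Logarithmic growth was known for characters modified at finitely many primes; see \cite{BCC} and Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{KMPT}. For general sequences we know of no published lower bound for $\Delta_f(H)$ that passes the Hilbert space barrier $\sqrt{\log H}$.

We also average over dilations, and our Proposition~\ref{prop:primepowers} is a relative of Tao's mean square estimate. We use neither the reduction to multiplicative functions nor \cite{MR}.

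\subsection{Entropy decrement}

The entropy decrement argument of \cite{TaoElliott} shows that, for most primes $p$, conditioning on divisibility by $p$ has little effect on correlations at distance $p$. We use the form with conditional entropies, due to Tao and Ter\"av\"ainen \cite{TT}. Frantzikinakis and Host \cite{FH} stated the resulting identities for general bounded sequences, and combined them with equidistribution along primes to rule out irrational spectrum for the Liouville function. Sections~\ref{subs:model}--\ref{subs:periodic} follow these ideas. We include the proofs, which are short in our setting.

\subsection{Irregularities of distribution}

Averaging over the common difference, so that a Fourier coefficient is moved to a low frequency, goes back to Roth \cite{Roth}. The passage from $\sqrt{\log}$ to $\log$ has a classical counterpart in Schmidt's theorem on planar point sets \cite{Schmidt}. Hal\'asz \cite{Halasz} proved that theorem with a Riesz product whose nonlinear terms are small, and we follow his scheme.

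Applied directly, the scheme gains a bounded amount from each power $p^k$. This loses when $p$ is large, since there are only $\log H/\log p$ such powers. It also loses when the energy lies at a high power $p^i$. We recover a factor of order $\log p^i$ from the rare differences that move a large coefficient to a frequency $h/p^k$ with small $h$. The frequencies of our Riesz product therefore depend on the difference, and most of Section~\ref{sec:riesz} is spent on controlling their interactions.

\subsection{Applications}

\begin{claim}
Let $c$ be the constant of Theorem~\ref{thm:main} and let $H\in\N$.
\begin{enumerate}
\item Every completely multiplicative $f$ with $|f|\equiv1$ satisfies $\sup_{a\ge0,\,h\le H}|\sum_{a<n\le a+h}f(n)|\ge c\log H$.
\item There is $N=N(H)$ such that every $f:\{1,\dots,N\}\to\{\pm1\}$ has a segment in its domain with at most $H$ terms and a sum of absolute value at least $c\log H$.
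\end{enumerate}
\end{claim}
\begin{proof}
The first part follows from $f(jd)=f(j)f(d)$. If the second failed for every $N$, a pointwise limit of a subsequence of counterexamples would contradict Theorem~\ref{thm:main}. Here we use that the supremum defining $\Delta_f(H)$ is attained when $f$ takes the values $\pm1$.
\end{proof}

\section{Preliminaries}

\subsection{Notation and standard facts}

The letter $p$ denotes a prime, $\phi$ is Euler's function, $\|y\|$ is the distance from $y$ to $\Z$, and $\bar u$ is the inverse of a unit $u$ modulo the relevant modulus. The constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute. We put $P=H^{1/100}$, and we assume that $H$ exceeds a large absolute constant unless stated otherwise.

We use the following classical facts about primes (see \cite{IK}).
\begin{itemize}
\item (Dirichlet) If $\gcd(u,Q)=1$, then $\sum_{p\equiv u\ (\mathrm{mod}\ Q)}1/p=\infty$.
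\item (Vinogradov) If $\alpha$ is irrational, then $\sum_{p\le y}e(p\alpha)=o(\pi(y))$. By partial summation, $\sum_{p\le y}e(p\alpha)/p=o(\sum_{p\le y}1/p)$.
\item (Mertens) The product of $(1-1/p)^{-1}$ over any set of at most $M$ primes is $O(\log 2M)$.
\end{itemize}
We write $\Ent$ for Shannon entropy and $I$ for mutual information. Besides the chain rule we use two facts (see \cite{CT}). If $Y_1,\dots,Y_n$ are independent, then $\sum_jI(X;Y_j)\le I(X;Y_1,\dots,Y_n)$. By Pinsker's inequality, the law of $(X,Y)$ is within total variation distance $\sqrt{I(X;Y)/2}$ of the product of its marginals.

\subsection{Averaged partial sums}

Let $G:\Z/Q\Z\to[-1,1]$ be $(H,K)$-balanced. For a unit $u$ define
\[
T_u(t):=\frac1H\sum_{h=1}^H\sum_{j=0}^{h-1}G\big(\bar u(t+j)\big),
\qquad
m(\theta):=\frac1H\sum_{h=1}^H\sum_{j=0}^{h-1}e(j\theta).
\]

\begin{observation}\label{obs:multiplier}
We have $|T_u|\le K$ and $\wh{T_u}(\theta)=m(\theta)\wh G(u\theta)$. Moreover $|m|\le H$, $m(0)\ge H/2$, and
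\[
\frac1{4\pi\|\theta\|}\le|m(\theta)|\le\frac1{2\|\theta\|}\qquad\text{whenever }\|\theta\|\ge 1/H .
\]
\end{observation}
\begin{proof}
Only the last display needs an argument. We have $(1-e(\theta))m(\theta)=1-\frac1H\sum_{h=1}^He(h\theta)$. The average on the right has modulus at most $1/(2H\|\theta\|)\le\frac12$, and $4\|\theta\|\le|1-e(\theta)|\le2\pi\|\theta\|$.
\end{proof}

\subsection{Averaging over the difference}

We write $\E_u$ for the average over a uniform $u\in(\Z/Q\Z)^\times$.

\begin{observation}\label{obs:lift}
Suppose that $bq\mid Q$ and that every prime factor of $b$ divides $q$. Then $V_q(G_b)\le b\,V_{bq}(G)$, and for $n,v$ coprime to $q$,
\[
\E_u\Big[\wh G\Big(\frac{un}{bq}\Big)\ \Big|\ u\equiv v\ (\mathrm{mod}\ q)\Big]=\frac1b\,\wh{G_b}\Big(\frac{vn}q\Big).
\]
\end{observation}
\begin{proof}
Expanding $G(bt)$ in its Fourier series gives $\wh{G_b}(x/q)=\sum_y\wh G(y/(bq))$, where $y$ runs over the $b$ residues modulo $bq$ that are congruent to $x$ modulo $q$. If $x$ is a unit, then so is each such $y$. The inequality follows by Cauchy--Schwarz. The identity holds because, under the conditioning, $un$ is uniform among these residues for $x=vn$.
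\end{proof}

\section{From sequences to periodic functions}\label{sec:transfer}

Throughout this section $f$ has modulus one and $K=\Delta_f(H)+1$. We first attach balanced periodic functions to $f$, and then locate their energy.

\begin{propos}\label{prop:transfer}
There are numbers $\sigma(q)\ge0$, $q\in\N$, and for each $Q$ a random function $G:\Z/Q\Z\to[-1,1]$, such that
\begin{enumerate}
\item[(i)] $G$ is almost surely $(H,K)$-balanced;
\item[(ii)] $\E V_q(G_b)=\sigma(q)$ whenever $bq\mid Q$;
\item[(iii)] $\sum_q\sigma(q)\ge\frac13-K^2/H$.
\end{enumerate}
\end{propos}

The proof occupies the next three subsections.

\subsection{A stationary model}\label{subs:model}

For bounded $\psi:\N\to\C$, let $\cL_n\psi(n)$ be the limit of $\frac1{\log N}\sum_{n\le N}\psi(n)/n$ along a fixed non-principal ultrafilter. This mean ignores finite sets, is shift invariant, and satisfies
\[
\cL_n\big(\mathbf 1_{b\mid n}\psi(n)\big)=\tfrac1b\,\cL_n\psi(bn).
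\]
Let $\cM$ be an invariant mean on the commutative semigroup $(\N,\times)$, so that $\cM_d\psi(bd)=\cM_d\psi(d)$.

Either the real or the imaginary part of $f$, call it $g_0$, satisfies $\cM_d\cL_n\,g_0(dn)^2\ge\frac12$. Round $g_0$ towards zero to a multiple of $1/H$, call the result $g$, and put $g(n)=0$ for $n\le0$. Then $g$ takes values in a finite set $\Sigma\subset[-1,1]$, and
\[
\Delta_g(H)\le K,\qquad \cM_d\cL_n\,g(dn)^2\ge\tfrac12-\tfrac2H\ge\tfrac13 .
\]
Let $\wh\Z$ be the group of profinite integers. By the Riesz representation theorem there is a random element $(X,Y)$ of $\Sigma^\Z\times\wh\Z$ such that
\[
\E\,\Phi(X,Y)=\cM_d\cL_n\,\Phi\big((g(d(n+j)))_{j\in\Z},\,n\big)
\]
for all continuous $\Phi$. It has three properties.
\begin{enumerate}
\item[(S1)] Its law is invariant under the shift $(X,Y)\mapsto((X_{j+1})_j,Y+1)$. In particular, $Y$ is uniform modulo every integer.
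\item[(S2)] $\E X_0^2\ge\frac13$, and almost surely $|X_1+\dots+X_h|\le K$ for all $h\le H$.
\item[(S3)] Conditionally on $b\mid Y$, the pair $((X_{bj})_j,Y/b)$ has the law of $(X,Y)$.
\end{enumerate}
The first two are immediate. For the third, the stated properties of $\cL$ and $\cM$ give
\[
\E\big[\mathbf 1_{b\mid Y}\Phi((X_{bj})_j,Y/b)\big]
=\tfrac1b\,\cM_d\cL_n\,\Phi\big((g(bd(n+j)))_j,n\big)=\tfrac1b\,\E\,\Phi(X,Y).
\]

\subsection{Progressions with prime difference}

Let $\eta_p$ be the total variation distance between the laws of $(X_p,X_{2p},\dots,X_{Hp})$ and $(X_1,\dots,X_H)$.

\begin{lemma}\label{lem:entropy}
We have $\sum_p\eta_p^2/p<\infty$.
\end{lemma}
\begin{proof}
For $s\ge0$ put $N_s=(H+1)2^{s+1}$ and $W_s=(X_1,\dots,X_{N_s})$. Let $Y_s$ be the list of residues of $Y$ modulo the primes in $(2^s,2^{s+1}]$. The residues of $Y$ modulo distinct primes are independent.

Take $p\in(2^s,2^{s+1}]$ and let $t\in\{0,\dots,p-1\}$ satisfy $p\mid Y+t$. The vector $(X_{t+p},\dots,X_{t+Hp})$ is a function of $W_s$ and $Y\bmod p$. By (S1) and (S3) it has the law of $(X_1,\dots,X_H)$. If $Y\bmod p$ is replaced by an independent copy, then by (S1) the vector has the law of $(X_p,\dots,X_{Hp})$. Pinsker's inequality and the independence of the residues give
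\[
2\sum_{2^s<p\le2^{s+1}}\eta_p^2\le\sum_{2^s<p\le2^{s+1}}I(W_s;Y\bmod p)\le I(W_s;Y_s)\le I(W_s;Y_s\mid Y_0,\dots,Y_{s-1}).
\]
Put $\kappa_s=\Ent(W_s\mid Y_0,\dots,Y_{s-1})/N_s$. A shift acts bijectively on the residues of $Y$, so the two halves of $W_{s+1}$ have the same entropy given $Y_0,\dots,Y_s$. Hence
\[
\kappa_{s+1}\le\frac{\Ent(W_s\mid Y_0,\dots,Y_s)}{N_s}=\kappa_s-\frac{I(W_s;Y_s\mid Y_0,\dots,Y_{s-1})}{N_s}.
\]
Since $0\le\kappa_s\le\log|\Sigma|$, summing over $s$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transfer}}\label{subs:periodic}

For $\theta\in\Q/\Z$ the limit
\[
F(\theta):=\lim_{N\to\infty}\frac1N\sum_{j=1}^NX_j\,e(-\theta(Y+j))
\]
exists almost surely and in $L^2$, by the ergodic theorem, and it is shift invariant. Define
\[
\sigma(q):=\sum_{x\in(\Z/q\Z)^\times}\E|F(x/q)|^2,\qquad
G(t):=\sum_{\theta:\,Q\theta=0}F(\theta)e(\theta t)=\lim_{N\to\infty}\frac QN\sum_{\substack{1\le j\le N\\ Y+j\equiv t\ (Q)}}X_j .
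\]
The last expression shows that $G$ takes values in $[-1,1]$.

\emph{Proof of (i).} Fix $t$, a unit $u$ and $h\le H$, and let $p\equiv u\pmod Q$. Then $\sum_{i=1}^hG(t+ui)$ is the limiting average of $\sum_{i=1}^hX_{j+pi}$ over those $j$ with $Y+j\equiv t\pmod Q$. By convexity, (S1) and (S2),
\[
\E\Big(\Big|\sum_{i=1}^hG(t+ui)\Big|-K\Big)^+\le Q\,\E\Big(\Big|\sum_{i=1}^hX_{pi}\Big|-K\Big)^+\le QH\eta_p .
\]
By Lemma~\ref{lem:entropy} and Dirichlet's theorem, $\eta_p$ takes arbitrarily small values on this residue class.

\emph{Proof of (ii).} Let $\theta=x/q$. Since $bq\mid Q$,
\[
\wh{G_b}(\theta)=\sum_{\xi:\,b\xi=\theta}F(\xi)=\lim_{N\to\infty}\frac bN\sum_{\substack{1\le j\le N\\ b\mid Y+j}}X_j\,e\Big(-\theta\,\frac{Y+j}b\Big).
\]
This variable is shift invariant, and the shift permutes the classes of $Y$ modulo $b$ cyclically. Conditioning on $b\mid Y$ therefore does not change its law. On that event it equals $F(\theta)$ computed for the pair $((X_{bj})_j,Y/b)$. By (S3) it has the law of $F(\theta)$.

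\emph{Proof of (iii).} Let $\lambda$ be the spectral measure of $X$ on $\R/\Z$, so that $\E X_0X_j=\int e(j\alpha)\,d\lambda(\alpha)$. Its total mass is at least $\frac13$, and $\lambda(\{\theta\})=\E|F(\theta)|^2$ for rational $\theta$. For every $p$,
\[
\int\Big|\sum_{j=1}^He(jp\alpha)\Big|^2d\lambda(\alpha)=\E\Big(\sum_{j=1}^HX_{pj}\Big)^2\le K^2+H^2\eta_p .
\]
Average over $p\le y$ with weights proportional to $1/p$, and let $y\to\infty$. The right side tends to $K^2$, by Lemma~\ref{lem:entropy} and Cauchy--Schwarz. The averaged integrand tends to $H$ at every irrational $\alpha$, by Vinogradov's theorem. By Fatou's lemma the irrationals have $\lambda$-measure at most $K^2/H$. \qed

\subsection{Reduction to prime powers}

\begin{propos}\label{prop:primepowers}
The numbers of Proposition~\ref{prop:transfer} satisfy
\[
\sum_{p^i\le P,\ i\ge1}\sigma(p^i)\ge\frac13-O\Big(\frac{K^2}{\log^2H}\Big).
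\]
\end{propos}
\begin{proof}
Let $m_2(q)$ be the average of $|m(x/q)|^2$ over the units $x$ modulo $q$. Apply Parseval's identity to $T_u$, average over $u$ and $G$, and let $Q$ run through the factorials. This gives
\begin{equation}\label{eq:parseval}
\sum_q\sigma(q)\,m_2(q)\le K^2 .
\end{equation}
By Observation~\ref{obs:multiplier} we have $m_2(1)\gg H^2$. For $2\le q\le H$ the term $x=1$ gives $m_2(q)\gg q$.

Suppose that $q>H$ has $\omega$ distinct prime factors. By inclusion--exclusion, the number of units $x$ with $H^{-1/2}\le x/q\le2H^{-1/2}$ is $\phi(q)H^{-1/2}+O(2^\omega)$. As $2^\omega/\phi(q)\ll q^{-3/4}$, we get $m_2(q)\gg H^{1/2}$. It follows from \eqref{eq:parseval} that $q=1$ and all $q>P$ together contribute $O(K^2/P)$ to $\sum_q\sigma(q)$.

It remains to treat those $q\le P$ whose radical $r=\prod_{p\mid q}p$ has two distinct prime factors $p_1,p_2$. Let $\tau_r$ be the maximum of $q\sigma(q)$ over $q\le P$ with radical $r$, attained at $q_r$. The sum of $1/q$ over all $q$ with radical $r$ is $1/\phi(r)$. So those up to $P$ contribute at most $\tau_r/\phi(r)$ to $\sum_q\sigma(q)$.

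By Proposition~\ref{prop:transfer}(ii) and Observation~\ref{obs:lift}, each $q'=q_rp_1^sp_2^t$ with $s,t\ge0$ satisfies $q'\sigma(q')\ge\tau_r$. Taking $p_1^s,p_2^t\le H^{1/3}$ produces at least $\log^2H/(9\log^2r)$ such numbers. All of them have radical $r$ and are at most $H$. Since $\log^2r\ll\phi(r)$, inequality \eqref{eq:parseval} yields
\[
\sum_r\frac{\tau_r}{\phi(r)}\ll\frac1{\log^2H}\sum_{2\le q'\le H}q'\sigma(q')\ll\frac{K^2}{\log^2H}.
\]
Now apply Proposition~\ref{prop:transfer}(iii).
\end{proof}

\section{The adapted Riesz product}\label{sec:riesz}

In this section we prove Theorem~\ref{thm:periodic} and deduce Theorem~\ref{thm:main}. Fix $G$ as in Theorem~\ref{thm:periodic}. For each unit $u$ we construct a probability density on $\Z/Q\Z$ under which $T_u$ has a large mean, on average over $u$. The density has one factor for each prime $p\le P$.

Until Section~\ref{subs:proof2} the prime $p$ is fixed. A \emph{level} is an integer $k$ with $H^{4/5}\le p^k\le H^{9/10}$. For a level $k$ and $i\ge1$ with $p^i\le P$, put
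\[
a_{k,i}:=V_{p^i}(G_{p^{k-i}})^{1/2},\qquad \Gamma_p:=\log p\sum_{k,i}a_{k,i}^2 .
\]
By Parseval's identity, $a_{k,i}\le1$. We use a large absolute constant $A\ge100$, which is fixed in Proposition~\ref{prop:gain}. Implied constants do not depend on $A$.

\subsection{Large coefficients at one level}

For a level $k$ let $\gamma_k=\max_i i\,a_{k,i}^{3/2}$, attained at $i=i_k$. Then
\begin{equation}\label{eq:gamma}
\sum_ia_{k,i}^2\le\int_0^\infty\min\big\{1,(\gamma_k/y)^{4/3}\big\}\,dy=4\gamma_k .
\end{equation}
We ignore levels with $\gamma_k=0$. For the others we write
\[
q_k=p^{i_k},\qquad a_k=a_{k,i_k},\qquad c_k(x)=\wh{G_{p^k/q_k}}(x/q_k),\qquad Z_k=q_k^{1/4},\qquad L_k=\sum_{1\le h\le Z_k}\frac1h .
\]
Note that $L_k\ge\max\{1,\log Z_k\}$.

\begin{lemma}\label{lem:peaks}
For each level $k$ there are an integer $1\le M_k\le q_k^{3/4}$, a set $\Pi_k$ of $M_k$ units modulo $q_k$, and a set $\cE_k$ of pairs $(x,h)$ with $x\in\Pi_k$, $1\le h\le Z_k$ and $p\nmid h$, such that
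\begin{enumerate}
\item[(a)] $|c_k(x)|\ge\delta_k:=\frac14a_kM_k^{-8/9}$ for all $x\in\Pi_k$;
\item[(b)] the residues $x\bar h$ modulo $q_k$, for $(x,h)\in\cE_k$, are distinct;
\item[(c)] $\sum_{(x,h)\in\cE_k}1/h\gg M_kL_k/\log(2M_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $k$. We have $\sum_x|c(x)|^2=a^2$, summed over units, and $\sum_jj^{-4/3}<4$. Hence for some $j\le q$ the $j$-th largest value of $|c|$ on the units is at least $\frac12aj^{-2/3}$. Let $M=\lfloor j^{3/4}\rfloor$, and let $\Pi$ consist of $M$ units with the largest values of $|c|$. As $j\le(2M)^{4/3}$, we obtain (a).

For distinct $x,x'\in\Pi$ there is at most one reduced fraction $s/t$ with $1\le s,t\le Z$, $p\nmid st$ and $xt\equiv x's\pmod q$. Indeed, a second one $s'/t'$ would satisfy $st'\equiv s't\pmod q$, with both sides less than $q$. If the fraction exists and $s>1$, declare one prime factor of $s$ \emph{forbidden} for $x$. Declare $p$ forbidden as well. Let $\cE$ consist of the pairs $(x,h)$ with $h\le Z$ such that no prime forbidden for $x$ divides $h$.

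Suppose that $x\bar h\equiv x'\bar h'$ for two pairs in $\cE$ with $x\ne x'$. Then $h/h'$ reduces to the fraction $s/t$ of the ordered pair $(x,x')$, and $t/s$ is the fraction of $(x',x)$. Since $s\mid h$ and $t\mid h'$, the construction forces $s=t=1$. This gives $x=x'$, a contradiction. If $x=x'$ then clearly $h=h'$, so (b) holds.

At most $M$ primes are forbidden for $x$. Every integer up to $Z$ is a product of forbidden primes and an integer $h$ with $(x,h)\in\cE$. By Mertens' estimate, $L\ll\log(2M)\sum_{h:(x,h)\in\cE}1/h$. Summing over $x$ gives (c).
\end{proof}

We shall use the bounds $\delta_k\le\frac14$ and $M_k\le\delta_k^{-2}$, which follow from $a_k\le1$.

\subsection{Separating the levels}

Define the \emph{radius} and the \emph{weight} of a level by
\[
r_k:=A\log_2(1/\delta_k)\ge2A,\qquad w_k:=\delta_kM_k^{17/18}L_k=\tfrac14a_kM_k^{1/18}L_k .
\]

\begin{lemma}\label{lem:levels}
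There is a set $\cK$ of levels such that $|k-k'|\ge\max\{r_k,r_{k'}\}$ for all distinct $k,k'\in\cK$, and
\[
\Gamma_p\ll A^3\sum_{k\in\cK}w_k .
\]
\end{lemma}
\begin{proof}
Repeatedly put into $\cK$ a remaining level $k$ with the largest value of $r_k^2\gamma_k$, and remove all remaining $k'$ with $|k-k'|<\max\{r_k,r_{k'}\}$. Each removed level has $\gamma_{k'}\le r_k^2\gamma_k/r_{k'}^2$. At most $2r_k+1$ of them satisfy $|k-k'|<r_k$, and the rest satisfy $r_{k'}>|k-k'|\ge1$. So the removed values of $\gamma$ add up to $O(r_k^3\gamma_k)$.

Next, $r_k^3\ll A^3\delta_k^{-1/18}\ll A^3a_k^{-1/18}M_k^{1/18}$ and $\gamma_k\log p=a_k^{3/2}\log q_k\le4a_k^{3/2}L_k$. Hence $r_k^3\gamma_k\log p\ll A^3w_k$. The lemma follows from \eqref{eq:gamma}.
\end{proof}

\subsection{Separating the frequencies}

A pair $(x,h)\in\cE_k$ will contribute the frequency $h/p^k$ when $u\equiv x\bar h\pmod{q_k}$. We now discard some pairs, so that the frequencies belonging to any one $u$ differ in size.

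\begin{lemma}\label{lem:thin}
If $A$ is large enough, there are subsets $\cE_k'\subseteq\cE_k$, $k\in\cK$, with the following properties.
\begin{enumerate}
\item[(a)] Let $k\ne k'$, $(x,h)\in\cE'_k$ and $(x',h')\in\cE'_{k'}$. If $x\bar h\equiv x'\bar h'$ modulo $\min\{q_k,q_{k'}\}$, then the ratio of $h/p^k$ to $h'/p^{k'}$ lies outside $[\frac14,4]$.
\item[(b)] $\displaystyle\sum_{k\in\cK}\delta_k\sum_{(x,h)\in\cE'_k}\frac1h\gg\sum_{k\in\cK}w_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k'<k$ belong to $\cK$, and put $j=k-k'$ and $q_0=\min\{q_k,q_{k'}\}$. Say that $k'$ \emph{threatens} $(x,h)\in\cE_k$ if some $(x',h')\in\cE_{k'}$ satisfies
\[
xh'\equiv x'h\pmod{q_0},\qquad \tfrac14h'p^j\le h\le4h'p^j .
\]
Fix $x$. For a given $(x',h')$, these conditions confine $h$ to one residue class within an interval. The corresponding sum of $1/h$ is at most $4/(h'p^j)+16/q_0$.

Only pairs with $h'\le4Z_kp^{-j}$ are relevant. Since $j\ge r_{k'}$, we have $M_{k'}\le2^{j/2}$. The number of relevant pairs is therefore at most $4M_{k'}Z_kp^{-j}\le q_k$. It is also at most $M_{k'}Z_{k'}\le q_{k'}$, and hence at most $q_0$. So for our fixed $x$, the sum of $1/h$ over the pairs threatened by $k'$ is at most
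\[
4L_k2^{-j/2}+16,
\]
and it is zero unless $2^j\le4Z_k$.

As $k'$ varies, the values of $j$ are at least $2A$ and are at least $2A$ apart. Let $N(x,h)$ be the number of levels that threaten $(x,h)$. Summing over $k'$ and $x$ gives
\[
\sum_{(x,h)\in\cE_k}\frac{N(x,h)}h\ll\frac{M_kL_k}A .
\]
By Lemma~\ref{lem:peaks}(c), the average $\overline N$ of $N$ over $\cE_k$, with weights proportional to $1/h$, is $O(A^{-1}\log2M_k)$.

Now keep each level of $\cK$ independently with probability $\frac12$. If $k$ is kept, let $\cE_k'$ consist of the pairs of $\cE_k$ that no kept level threatens. Otherwise let $\cE'_k$ be empty. Then (a) always holds. By Jensen's inequality, for large $A$,
\[
\E\sum_{(x,h)\in\cE'_k}\frac1h=\frac12\sum_{(x,h)\in\cE_k}\frac{2^{-N(x,h)}}h\gg\frac{M_kL_k}{\log 2M_k}\,2^{-\overline N}\gg M_k^{17/18}L_k .
\]
Thus (b) holds in expectation, and hence for some outcome.
\end{proof}

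\subsection{The gain from one prime}

Given a unit $u$, call $k\in\cK$ \emph{active} if $u\equiv x\bar h\pmod{q_k}$ for some $(x,h)\in\cE'_k$. This pair is unique by Lemma~\ref{lem:peaks}(b). Let $\theta_k$ be the real number $h/p^k$, and choose $\zeta_k$ of modulus one with $\zeta_km(\theta_k)c_k(x)>0$. All of this depends only on $u$ modulo $q_k$. Define
\begin{equation}\label{eq:riesz}
R_{p,u}(t):=\prod_{k\text{ active}}\Big(1+\re\big(\zeta_ke(-\theta_kt)\big)\Big)=\sum_\eps\rho_\eps\, e(-\theta_\eps t).
\end{equation}
Here $\eps$ runs over the \emph{patterns} in $\{0,\pm1\}^\cK$ that are supported on active levels. We have $\theta_\eps=\sum_k\eps_k\theta_k$ and $|\rho_\eps|\le1$.

If $k$ is the largest level in the support of $\eps\ne0$, then $\theta_\eps=n/p^k$ with $p\nmid n$. Hence $R_{p,u}$ is a non-negative function of mean one. Lemma~\ref{lem:thin}(a) shows that, for $\eps\ne0$,
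\begin{equation}\label{eq:lacunary}
\tfrac23\max_{k:\,\eps_k\ne0}\theta_k\le|\theta_\eps|\le\tfrac43\max_{k:\,\eps_k\ne0}\theta_k<\tfrac12 .
\end{equation}
Write $\langle T,R\rangle=\frac1Q\sum_tT(t)R(t)$.

\begin{propos}\label{prop:gain}
If $A$ is a sufficiently large absolute constant, then $\E_u\langle T_u,R_{p,u}-1\rangle\gg A^{-3}\Gamma_p$.
\end{propos}
\begin{proof}
We have $\langle T_u,R_{p,u}-1\rangle=\sum_{\eps\ne0}\rho_\eps\wh{T_u}(\theta_\eps)$. Let $q$ be a power of $p$ with $1<q\le P$, let $k$ be a level, and let $n,v$ be coprime to $p$ with $|n|<p^k/2$. By Observations~\ref{obs:multiplier} and~\ref{obs:lift},
\begin{equation}\label{eq:oneclass}
\E_u\Big[\mathbf 1_{u\equiv v\ (q)}\,\wh{T_u}\Big(\frac n{p^k}\Big)\Big]=\frac q{\phi(q)}\,\frac{m(n/p^k)}{p^k}\;\wh{G_{p^k/q}}\Big(\frac{vn}q\Big).
\end{equation}
The factor in front of the last Fourier coefficient has modulus between $1/(4\pi|n|)$ and $1/|n|$.

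\medskip\noindent\textbf{Linear terms.}
As $T_u$ is real, the two patterns supported on a single active level $k$ contribute $\re(\zeta_k\wh{T_u}(\theta_k))$. Apply \eqref{eq:oneclass} with $q=q_k$, $v=x\bar h$ and $n=h$. By the choice of $\zeta_k$ and Lemmas~\ref{lem:peaks}(a) and~\ref{lem:thin}(b), the expected total of these terms is at least
\begin{equation}\label{eq:linear}
\frac1{4\pi}\sum_{k\in\cK}\delta_k\sum_{(x,h)\in\cE'_k}\frac1h\gg\sum_{k\in\cK}w_k .
\end{equation}

\medskip\noindent\textbf{Grouping the other terms.}
A pattern with at least two non-zero entries has \emph{type} $(k,\ell)$ if $k$ is the largest level in its support, and $\ell$ is the level in its support with the largest modulus $q_\ell$. Ties are broken in favour of the larger level.

Fix a type and write $q=q_\ell$. For a pattern of this type, the class of $u$ modulo $q$ determines whether its support is active, and if so it determines $\rho_\eps$ and $\theta_\eps$. By \eqref{eq:oneclass}, the expected total of the terms of this type has modulus at most
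\begin{equation}\label{eq:type}
S_{k,\ell}:=\sum_{(x,h)\in\cE'_\ell}\ \sum_\eps\frac{|c(x\bar hn)|}{|n|},
\qquad\text{where}\quad c(y)=\wh{G_{p^k/q}}(y/q),\quad n=p^k\theta_\eps .
\end{equation}
The inner sum is over the patterns of type $(k,\ell)$ that occur when $u\equiv x\bar h\pmod q$. Note that $\sum_y|c(y)|^2\le1$.

Write $n/h=\beta/\alpha$ in lowest terms with $\alpha>0$. Both $\alpha$ and $\beta$ are coprime to $p$, and \eqref{eq:lacunary} gives
\begin{equation}\label{eq:ratio}
\frac{|\beta|}\alpha=\frac{|n|}h\ge\frac23\,p^{k-\ell}\ge\frac23 .
\end{equation}
We claim that
\[
|\beta|\ge B_0:=\tfrac13\,2^{\max\{k-\ell,\,r_\ell\}} .
\]
If $k>\ell$, then $k-\ell\ge r_\ell$ and the claim follows from \eqref{eq:ratio}. If $k=\ell$, let $k'$ be the second largest level in the support. Then $n-\eps_kh$ is a non-zero multiple of $p^{k-k'}$, and hence so is $\beta-\eps_k\alpha$. This gives $\frac52|\beta|\ge2^{k-k'}\ge2^{r_\ell}$, as claimed.

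\medskip\noindent\textbf{Counting patterns.}
Fix $(x,h)$, and take two different patterns in the inner sum of \eqref{eq:type}, with numerators $n$ and $n'$. Let $k'$ be the largest level at which they differ. That level contributes to $n-n'$ a term of $p$-adic valuation $k-k'$ or $k-k'+1$. Smaller levels contribute multiples of $p^{k-k'+2}$. So $n-n'$ is a non-zero multiple of $p^{k-k'}$, and the same holds for $\beta\alpha'-\beta'\alpha$.

Let $B\ge B_0$. If $|\beta|,|\beta'|<2B$, then $\alpha,\alpha'<3B$ by \eqref{eq:ratio}, and so
\begin{equation}\label{eq:det}
|\beta\alpha'-\beta'\alpha|<12B^2 .
\end{equation}
A pattern with $|\beta|<2B$ is therefore determined by its entries at the levels $k'\in\cK$ with $1\le2^{k-k'}<12B^2$. There are at most $1+\log_2(12B^2)/(2A)$ such levels. We conclude that, for each $(x,h)$,
\begin{equation}\label{eq:count}
\#\{\eps:\ |\beta|<2B\}\ll B^{1/4}.
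\end{equation}

\medskip\noindent\textbf{Summing the errors.}
Fix $x$, and consider the part of \eqref{eq:type} with this $x$ and with $B\le|\beta|<2B$. We show that it is $O(L_\ell B^{-1/4})$.

Suppose first that $12B^2>q$. Then there are at most $Z_\ell\ll B^{1/2}$ values of $h$. Each term is at most $1/|n|\le1/B$, so \eqref{eq:count} gives the bound.

Suppose next that $12B^2\le q$. By \eqref{eq:det}, different fractions $\beta/\alpha$ give different arguments $x\bar hn\equiv x\beta\bar\alpha$ of $c$. Let $\nu(\beta/\alpha)$ be the sum of $1/|n|$ over the pairs $(h,\eps)$ that give the fraction $\beta/\alpha$. Such a pair has $h=t\alpha$ and $n=t\beta$ for an integer $1\le t\le Z_\ell$. It is determined by $t$, since different patterns have different numerators. Hence $\nu\le L_\ell/B$. Also $\sum\nu\ll L_\ell B^{1/4}$, by \eqref{eq:ratio} and \eqref{eq:count}. By Cauchy--Schwarz, the part in question is at most
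\[
\Big(\sum\nu^2\Big)^{1/2}\ll L_\ell B^{-3/8}.
\]

Summing over $x\in\Pi_\ell$ and over $B=B_0,2B_0,4B_0,\dots$ gives $S_{k,\ell}\ll M_\ell L_\ell B_0^{-1/4}$. Any $k>\ell$ in $\cK$ satisfies $k-\ell\ge r_\ell$, so
\[
\sum_{k\in\cK,\ k\ge\ell}S_{k,\ell}\ll M_\ell L_\ell\,2^{-r_\ell/4}=M_\ell L_\ell\,\delta_\ell^{A/4}\le\delta_\ell^{A/4-2}w_\ell\le4^{2-A/4}w_\ell .
\]
Fix $A$ so large that Lemma~\ref{lem:thin} applies and that the sum of these errors over $\ell\in\cK$ is at most half of the lower bound in \eqref{eq:linear}. Lemma~\ref{lem:levels} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:periodic}}\label{subs:proof2}

Let $R_u=\prod_{p\le P}R_{p,u}$. This function is non-negative, and it has mean one by the Chinese remainder theorem. As $|T_u|\le K$,
\begin{equation}\label{eq:allprimes}
2K\ge\E_u\langle T_u,R_u-1\rangle=\sum_{p\le P}\E_u\langle T_u,R_{p,u}-1\rangle+\sum_{|S|\ge2}\E_u\Big\langle T_u,\prod_{p\in S}(R_{p,u}-1)\Big\rangle,
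\end{equation}
where $S$ runs over sets of primes up to $P$.

Fix $S$ with $|S|=s\ge2$. Let $q$ be the product, over $p\in S$, of the largest power of $p$ not exceeding $P$. Condition on $u$ modulo $q$. This fixes $R_{p,u}$ for all $p\in S$. Each of these functions has at most $3^{1+(\log_2H)/(2A)}\le H^{1/100}$ terms in \eqref{eq:riesz}.

Every term of $\prod_{p\in S}(R_{p,u}-1)$ has a frequency with exact denominator $\prod_{p\in S}p^{k_p}$, where each $p^{k_p}\ge H^{4/5}$. Write this denominator as $bq$, so that $b\ge H^{0.79s}$. By Observations~\ref{obs:multiplier} and~\ref{obs:lift}, the conditional expectation of the pairing of this term with $T_u$ has modulus at most $H/b$.

There are at most $H^{s/100}$ sets $S$ of size $s$. So the last sum in \eqref{eq:allprimes} has modulus at most $\sum_{s\ge2}H^{1-0.77s}\le1$. Proposition~\ref{prop:gain} now gives $\sum_{p\le P}\Gamma_p\ll A^3(K+1)$, which is the assertion. \qed

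\subsection{Proof of Theorem~\ref{thm:main}}

Since $\Delta_f(H)\ge1$, bounded values of $H$ are covered by decreasing $c$. Let $H$ be large and put $K=\Delta_f(H)+1$. Apply Theorem~\ref{thm:periodic} to the random function of Proposition~\ref{prop:transfer} with $Q=\lcm(1,\dots,H)$, and take expectations.

Each prime $p\le P$ has at least $\frac{\log H}{10\log p}-1\ge\frac{\log H}{20\log p}$ levels. Hence Proposition~\ref{prop:transfer}(ii) gives
\[
\frac{\log H}{20}\sum_{p^i\le P,\ i\ge1}\sigma(p^i)\le C(K+1).
\]
Together with Proposition~\ref{prop:primepowers}, this yields
\[
\frac13\ll\frac K{\log H}+\frac{K^2}{\log^2H}.
\]
Thus $K\gg\log H$, and the theorem follows from $\Delta_f(H)\ge K/2$. The matching upper bound is \eqref{eq:upper}. \qed

\end{document}
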